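\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[The complete divisibility conjecture]{Hessian matrix factorizations and the complete divisibility conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Matrix factorization, Hessian matrix, dual variety, codegree, Segre's inequality, Jordan algebra}

\begin{abstract}
We prove the complete divisibility conjecture of Russo and Zak, which lists the projective varieties attaining Segre's lower bound for the degree of the dual hypersurface. No smoothness is assumed. We deduce it from a classification, in every degree, of the forms whose Hessian matrix is part of a matrix factorization of the form itself. They are the products of powers of the generic norms of simple Jordan algebras.
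\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\C[x_0,\dots,x_N]$ be a nonzero form of degree $d\ge 2$, and let $H$ be its Hessian matrix. Following Eisenbud's terminology \cite{Eis80}, we say that $H$ \emph{induces a matrix factorization} of $f$ if $HQ=QH=f\cdot\Id$ for some polynomial matrix $Q$. This is a strong restriction when $d\geq 3$. For instance, if $f$ is irreducible, it forces $\det H$ to be a constant times a power of $f$.

The same condition arises in projective geometry. Let $Z\subsetneq\PP^N$ be an irreducible nondegenerate variety of dimension $n$ whose dual variety is a hypersurface $V(f)$, with $f$ irreducible. The degree $d$ of $f$ is the \emph{codegree} of $Z$. B.~Segre \cite{Seg51} showed that $f^{N-n-1}$ divides $\det H$. If $\det H$ is not identically zero, a comparison of degrees gives \emph{Segre's inequality}
\begin{equation}\label{eq:Segre}
d\ \ge\ \frac{2(N+1)}{n+2}.
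\end{equation}

It is then natural to ask which varieties attain this bound. The expected answer, due to Russo \cite{Rus03} and Zak \cite{Zak04}, is known as the \emph{complete divisibility conjecture}; see \cite{FL24}. The case $d=2$ is elementary. For $d=3$, the smooth case follows from Zak's classification of smooth varieties of codegree three \cite{Zak93}. Kim \cite{Kim20} classified the cubic forms whose Hessian induces a matrix factorization, using a correspondence of Pirio and Russo \cite{PR16} between quadro-quadric Cremona transformations and cubic Jordan algebras. These methods are specific to degree three.

We prove the conjecture in all degrees.

\begin{thm}\label{thm:A}
Let $Z\subsetneq\PP^N$ be an irreducible nondegenerate complex variety whose dual variety is a hypersurface of degree $d$ with nonzero Hessian determinant. Equality holds in \eqref{eq:Segre} if and only if $Z$ is projectively equivalent to one of the following:
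\begin{enumerate}
\item a smooth quadric hypersurface, where $d=2$;
\item the Veronese variety $v_2(\PP^{d-1})$, where $d\geq 3$;
\item the Segre variety $\PP^{d-1}\times\PP^{d-1}$, where $d\geq 3$;
\item the Grassmannian $\Gr(2,2d)$ in its Pl\"ucker embedding, where $d\geq 3$;
\item the Cayley plane $\mathbb{OP}^2\subset\PP^{26}$, where $d=3$.
\end{enumerate}
In particular, an extremal variety is smooth and homogeneous.
\end{thm}

Equality in \eqref{eq:Segre} says precisely that $H$ induces a matrix factorization of $f$ (Proposition \ref{prop:Segre}). Theorem \ref{thm:A} is therefore a consequence of the next result, in which $f$ may be reducible or nonreduced.

\begin{thm}\label{thm:B}
Let $f$ be a nonzero form of degree $d\ge2$ on a complex vector space $V$. The Hessian matrix of $f$ induces a matrix factorization of $f$ if and only if $V$ has the structure of a semisimple Jordan algebra $J_1\oplus\dots\oplus J_s$ such that
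\[
f=c\,N_1^{k_1}\cdots N_s^{k_s},\qquad c\in\C^*,\quad k_1,\dots,k_s\ge1,
\]
where $N_i$ is the generic norm of the simple summand $J_i$.
\end{thm}

We recover the product on $V$ from the third derivatives of $\log f$. This construction goes back to Koecher \cite{Koe99}, and the difficulty is to prove the Jordan identity. Our hypothesis means that the inverse of the Hessian matrix of $\log f$ has quadratic entries. A real, positive definite version of this condition was treated by Casalis \cite{Cas91}, who showed that exponential families with homogeneous quadratic variance are Wishart families on symmetric cones. Here no positivity is available, and we do not know in advance that the gradient map of $f$ is birational. Instead, we use the linearity of the fibers of the Gauss map to show that a certain rational tensor of degree one has no poles. It is thus linear, and the Jordan identity follows by comparing coefficients.

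Fu and Liu \cite{FL24} showed that the complete divisibility conjecture implies a characterization of the Hermitian symmetric spaces of tube type among Fano manifolds. That characterization now holds unconditionally (Corollary \ref{cor:Fano}).

The paper is organized as follows. In Section \ref{sec:prelim}, we collect facts on Gauss maps and Jordan algebras, and translate the extremal case of Segre's inequality into a condition on $\log f$. In Section \ref{sec:Jordan}, we construct the Jordan algebra and prove the two theorems.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$. Elements of $V=\C^{N+1}$ are column vectors, and $\langle u,v\rangle=u^Tv$. We write $D_u$ for the derivative in the direction $u$, applied entrywise to vectors and matrices. If $u$ is a vector field, $D_u$ is taken at each point in the direction of $u$ at that point.

\begin{notation}
We fix the following notation.
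\[
\begin{array}{rl}
f & \text{a nonzero form of degree $d\ge 2$ on $V$};\\
H & \text{the Hessian matrix of $f$};\\
y=\nabla f/f & \text{the gradient of $\log f$};\\
G=yy^T-H/f & \text{the Hessian matrix of $-\log f$}.
\end{array}
\]
Thus $D_uy=-Gu$. Euler's formula gives $Gx=y$ and $Hx=(d-1)fy$.
\end{notation}

We first recall a classical property of Gauss maps. Let $h$ be an irreducible form, and let $X\subset V$ be the cone $\{h=0\}$. The Gauss map $\gamma(x)=[\nabla h(x)]\in\PP^N$ is defined on the smooth locus of $X$, and the closure $X^*$ of its image is the dual variety. Biduality and generic smoothness imply the following; see \cite[Chapter 1]{GKZ94} and \cite[Chapter I]{Zak93}.

\begin{enumerate}
\item[(G)] Near a general point $p\in X$, the fiber of $\gamma$ through $p$ coincides with a linear subspace $F\subset V$ of dimension $N-\dim X^*$. Moreover, $\ker d\gamma_x=F$ for all $x\in F$ near $p$.
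\end{enumerate}

The inequality in the next proposition is Segre's. We include its proof in order to identify the case of equality.

\begin{prop}\label{prop:Segre}
Suppose that $f=h_1\cdots h_s$ is a product of pairwise nonproportional irreducible forms, and that $\det H\ne0$. Let $d_i=\deg h_i$, and let $n_i$ be the dimension of the dual variety of $\{h_i=0\}$. Then
\[
\sum_{i=1}^s d_i(n_i+2)\ \ge\ 2(N+1),
\]
with equality if and only if $H$ induces a matrix factorization of $f$.
\end{prop}

\begin{proof}
Let $p$ be a general point of $X=\{h_i=0\}$, and let $F$ be as in (G). Near $p$ the Gauss map is $x\mapsto[\nabla f(x)]$, so
\[
F=\{u\in T_pX \mid H(p)u\in\C\,\nabla f(p)\}.
\]
If $H(p)u=0$, then $(d-1)\langle\nabla f(p),u\rangle=\langle H(p)p,u\rangle=0$, and hence $u\in F$. On the other hand, $p\in F$ and $H(p)p\neq0$. Thus $\ker H(p)$ is a hyperplane in $F$, of dimension $r_i=N-n_i-1$.

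Consider the Smith normal form of $H$ over the discrete valuation ring $\C[x]_{(h_i)}$. Exactly $r_i$ of its diagonal entries are nonunits. Hence $\prod h_i^{r_i}$ divides $\det H$, and
\[
(N+1)(d-2)\ \ge\ \sum d_i(N-n_i-1).
\]
This is the stated inequality. Equality holds if and only if $\det H$ has no irreducible factors other than the $h_i$, and the nonunit diagonal entries at each $h_i$ have valuation one. These two conditions say that $fH^{-1}$ has no pole along any divisor, that is, it is a polynomial matrix.
\end{proof}

It is more convenient to work with $G$ than with $H$.

\begin{lem}\label{lem:P}
The matrix $H$ induces a matrix factorization of $f$ if and only if $\det G\neq 0$ and the entries of $P=G^{-1}$ are quadratic forms. In this case the complementary factor is
\begin{equation}\label{eq:Q}
Q=\frac{xx^T}{d-1}-P.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $Q=fH^{-1}$ is a polynomial matrix. It is symmetric and homogeneous of degree two, and $Qy=x/(d-1)$. Therefore
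\[
G\Big(\frac{xx^T}{d-1}-Q\Big)=\frac{yx^T}{d-1}-yy^TQ+\frac{HQ}{f}=\Id.
\]
Conversely, suppose that $P=G^{-1}$ has quadratic entries. It is symmetric and $Py=x$, so
\[
\frac Hf\Big(\frac{xx^T}{d-1}-P\Big)=yx^T-(yy^T-G)P=\Id.\qedhere
\]
\end{proof}

Both conditions in Lemma \ref{lem:P} are invariant under linear changes of coordinates.

\begin{defn}
A \emph{Jordan algebra} is a commutative, not necessarily associative algebra $J$ in which $u^2(ua)=u(u^2a)$ for all $u,a\in J$. Ours are finite dimensional and have a unit $e$. We write $L_u$ for multiplication by $u$, and put $U_u=2L_u^2-L_{u^2}$. A symmetric bilinear form $\tau$ on $J$ is \emph{associative} if $\tau(ab,c)=\tau(a,bc)$.
\end{defn}

We use the following standard facts; see \cite[Chapters I, V, VI]{Jac68} and \cite[Chapters II, III, VIII]{FK94}.

\begin{enumerate}
\item[(J1)] A Jordan algebra is power associative. An element $x$ is invertible if and only if $U_x$ is, and then $x^{-1}=U_x^{-1}x$. The differential of $x\mapsto x^{-1}$ is $-U_x^{-1}$.
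\item[(J2)] If $J$ has no nonzero ideal consisting of nilpotent elements, then $J$ is semisimple, that is, a direct sum of simple ideals.
\item[(J3)] Let $J$ be simple, with generic norm $N_J$ and generic trace $\tr$. Then $N_J$ is irreducible, the form $\tr(uv)$ is associative and nondegenerate, and $D_u\log N_J(x)=\tr(x^{-1}u)$ for invertible $x$.
\item[(J4)] The simple Jordan algebras are $\C$, whose norm is linear, and those in the table below. In the three middle rows $d\geq 3$.
\end{enumerate}
\[
\begin{array}{l|c|l|c|c}
J & \dim J & N_J & Z & \dim Z\\ \hline
\text{spin factor} & m\ge3 & \text{nondegenerate quadric} & \text{quadric} & m-2\\
\text{symmetric } d\times d & d(d+1)/2 & \text{determinant} & v_2(\PP^{d-1}) & d-1\\
\text{all } d\times d & d^2 & \text{determinant} & \PP^{d-1}\times\PP^{d-1} & 2d-2\\
\text{skew } 2d\times 2d & d(2d-1) & \text{Pfaffian} & \Gr(2,2d) & 4d-4\\
\text{Albert algebra} & 27 & \text{Cartan cubic} & \mathbb{OP}^2 & 16
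\end{array}
\]
Here $Z$ is the dual variety of the hypersurface $\{N_J=0\}$. It is the variety of elements of rank one; see \cite{Zak93, Cha03}.

\begin{exmp}\label{ex:Jordan}
Let $J=J_1\oplus\dots\oplus J_s$ be semisimple, and let $f=c\prod N_i^{k_i}$ have degree $d\geq 2$, with all $k_i\ge1$. The form $\tau(u,v)=\sum k_i\tr_i(u_iv_i)$ is nondegenerate, so we may choose coordinates in which $\tau=\langle\ ,\ \rangle$. By (J3) we have $y=x^{-1}$, and by (J1) we have $G=U_x^{-1}$. Lemma \ref{lem:P} gives the matrix factorization
\[
H\cdot\Big(\frac{xx^T}{d-1}-U_x\Big)=f\cdot\Id.
\]
This is the easy direction of Theorem \ref{thm:B}. For the Cartan cubic, this factorization appears in \cite{IM14, KS20}.
\end{exmp}

\begin{rem}
It is not enough to assume that $\det H$ is a power of $f$. The discriminant $f$ of binary cubics satisfies $\det H=cf^2$ with $c\neq 0$. Its dual variety is the twisted cubic, so $H$ has corank one at a general point of $\{f=0\}$. Hence $fH^{-1}$ has a pole there, and \eqref{eq:Segre} is strict.
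\end{rem}

\section{Constructing a Jordan algebra}\label{sec:Jordan}

Until the end of the proof of Theorem \ref{thm:B}, we assume that $H$ induces a matrix factorization of $f$. By Lemma \ref{lem:P}, $P=G^{-1}$ is a symmetric matrix of quadratic forms, and $Py=x$. For constant vectors $a,b\in V$, we define polynomial vector fields
\[
\xi_a=Pa,\qquad v_{a,b}=D_{\xi_a}\xi_b=(D_{Pa}P)\,b.
\]
They are homogeneous of degrees two and three.

\begin{lem}\label{lem:sym}
At every point of $V$, the expression $\langle v_{a,b},c\rangle$ is symmetric in $a,b,c\in V$. In particular,
\begin{equation}\label{eq:sym}
\langle v_{a,b},c\rangle=\big\langle (D_{Pc}P)\,a,\ b\big\rangle .
\end{equation}
\end{lem}

\begin{proof}
On $\{f\ne0\}$ we have $D_uP=-P(D_uG)P$. Hence
\[
\langle v_{a,b},c\rangle=-\big\langle (D_{Pa}G)Pb,\ Pc\big\rangle=(D^3\log f)(Pa,Pb,Pc),
\]
where $D^3\log f$ is the symmetric trilinear form of third derivatives. The symmetry extends to all of $V$ by continuity.
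\end{proof}

The matrix $G$ has double poles along $\{f=0\}$. The main step of the proof is that they disappear when $G$ is applied to $v_{a,b}$.

\begin{prop}\label{prop:key}
For all $a,b\in V$, the entries of $Gv_{a,b}$ are linear forms.
\end{prop}

\begin{proof}
Write $v=v_{a,b}$. The entries of $Gv$ are rational functions, homogeneous of degree one and regular on $\{f\neq0\}$. It suffices to show that they have no pole along any component $X=\{h=0\}$ of $\{f=0\}$.

Write $f=h^kg$ with $h$ irreducible and $h\nmid g$. We work on the open set $\{g\ne0\}$, where $w=\nabla g/g$ is regular and $y=k\nabla h/h+w$. On this set the vector fields
\[
\nu=hy=k\nabla h+hw,\qquad \sigma=\frac{x-Pw}{k}
\]
are regular. Along $X$ we have $\nu=k\nabla h$, so the Gauss map of $X$ is $x\mapsto[\nu(x)]$. The identity $Py=x$ becomes
\begin{equation}\label{eq:sigma}
P\nabla h=h\sigma .
\end{equation}

\smallskip
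\emph{Step 1. The pole is at most simple.}
Let $\lambda=\langle(D_\sigma P)a,b\rangle$, a regular function. At each point, apply \eqref{eq:sym} with $c=\nabla h$. By \eqref{eq:sigma}, we get
\[
D_vh=\langle v,\nabla h\rangle=h\lambda .
\]
Since $D_v\nu=(D_vh)\,y-hGv$, it follows that
\begin{equation}\label{eq:pole}
h\,Gv=\lambda\nu-D_v\nu .
\end{equation}
The right side is regular. We must show that it vanishes at a general point $p\in X$. Let $F$ be the linear subspace through $p$ given by (G).

\smallskip
\emph{Step 2. The vector $v(p)$ lies in $F$.}
Let $c\in V$. From \eqref{eq:sigma} and $D_{\xi_c}y=-GPc=-c$, we obtain
\begin{equation}\label{eq:flow}
D_{\xi_c}h=h\langle\sigma,c\rangle,\qquad
D_{\xi_c}\nu=\langle\sigma,c\rangle\,\nu-hc .
\end{equation}
The first equation says that $\xi_c$ is tangent to $X$. The second says that, along $X$, it lies in the kernel of the differential of the Gauss map. By (G), $\xi_c(x)\in F$ for all $x\in F$ near $p$.

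In particular, near $p$ the map $\xi_b$ sends $F$ into $F$, and $\xi_a(p)\in F$. Since $F$ is a linear space, the derivative $v(p)$ of $\xi_b$ in the direction $\xi_a(p)$ lies in $F$.

\smallskip
\emph{Step 3. The right side of \eqref{eq:pole} vanishes at $p$.}
The Gauss map is constant on $F$ near $p$. So $\nu|_F=\rho\cdot\nu(p)$ for a function $\rho$ on $F$, regular at $p$, with $\rho(p)=1$. Choose $\eta\in V$ such that $\langle u,\eta\rangle=d\rho_p(u)$ for all $u\in F$. Then
\begin{equation}\label{eq:eta}
(D_u\nu)(p)=\langle u,\eta\rangle\,\nu(p)\qquad\text{for all }u\in F.
\end{equation}
Take $u=\xi_c(p)$ and compare with \eqref{eq:flow}. Since $\nu(p)\neq0$, we find that $\langle P(p)c,\eta\rangle=\langle\sigma(p),c\rangle$ for all $c\in V$. As $P(p)$ is symmetric, this means
\[
P(p)\,\eta=\sigma(p).
\]
Now apply \eqref{eq:sym} at the point $p$ with $c=\eta$. It gives
\[
\langle v(p),\eta\rangle=\big\langle (D_{\sigma}P)(p)\,a,\ b\big\rangle=\lambda(p).
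\]
By Step 2, we may take $u=v(p)$ in \eqref{eq:eta}. Hence $(D_v\nu)(p)=\lambda(p)\nu(p)$, as required.
\end{proof}

Fix a point $e\in V$ with $f(e)\ne0$. The symmetric matrix $G(e)$ is invertible. After a linear change of coordinates, we may assume that $G(e)=P(e)=\Id$. Let $P(x,x')$ be the symmetric bilinear map with $P(x,x)=P(x)$. Then $(D_uP)(x)=2P(x,u)$, and
\[
v_{a,b}(x)=2P\big(x,P(x)a\big)b .
\]
We define a product on $V$ by
\[
ab=P(e,a)\,b=\tfrac12\,v_{a,b}(e).
\]
By Lemma \ref{lem:sym}, it is commutative and $\langle\ ,\ \rangle$ is an associative form. The vector $e$ is a unit, since $P(e,e)=\Id$.

\begin{prop}\label{prop:Jordan}
With this product, $V$ is a Jordan algebra, and $P(u)=U_u$ for all $u\in V$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:key}, $T(x;a,b)=\frac12G(x)v_{a,b}(x)$ is trilinear in $x,a,b$. It is symmetric in $a,b$ by Lemma \ref{lem:sym}. We have the polynomial identity
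\[
P\big(x,P(x)a\big)b=P(x)\,T(x;a,b).
\]
Substitute $x=e+tu$, so that $P(x)=\Id+2tL_u+t^2P(u)$. The constant term gives $T(e;a,b)=ab$. The coefficients of $t$ and $t^2$ give
\begin{align}
P(u,a)b+2(ua)b&=T(u;a,b)+2u(ab),\label{eq:t1}\\
2P(u,ua)b+\big(P(u)a\big)b&=2u\,T(u;a,b)+P(u)(ab).\label{eq:t2}
\end{align}

Putting $a=e$ in \eqref{eq:t1}, we get $T(u;e,b)=ub$. By symmetry, $T(u;a,e)=ua$. Putting $b=e$ in \eqref{eq:t1} then gives $P(u,a)e=ua$, and in particular $P(u)e=u^2$. Thus \eqref{eq:t2} with $a=e$ reads
\[
2P(u)b+u^2b=2u(ub)+P(u)b .
\]
This proves $P(u)=2L_u^2-L_{u^2}=U_u$.

By polarization, $P(u,a)=L_uL_a+L_aL_u-L_{ua}$. Hence $P(u,a)u=u^2a$ for every $a$, and \eqref{eq:t1} gives $T(u;a,u)=u^2a$. Now \eqref{eq:t2} with $b=u$ becomes
\[
2u^2(ua)+2u\big(u(ua)\big)-u(u^2a)=2u(u^2a)+2u\big(u(ua)\big)-u^2(ua).
\]
After cancellation this is $3u^2(ua)=3u(u^2a)$, the Jordan identity.
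\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
One direction is Example \ref{ex:Jordan}. For the other, give $V$ the Jordan algebra structure of Proposition \ref{prop:Jordan}. If $f(x)\ne0$, then $U_x=P(x)$ is invertible, and $y=P(x)^{-1}x=x^{-1}$ by (J1). In other words,
\begin{equation}\label{eq:dlog}
D_u\log f(x)=\langle x^{-1},u\rangle .
\end{equation}

We first show that $V$ is semisimple. Let $z\in V$ be nilpotent, and put $q(t)=f(e+tz)$, a nonzero polynomial. The inverse $(e+tz)^{-1}=\sum_{i\geq 0}(-tz)^i$ is polynomial in $t$. By \eqref{eq:dlog}, so is
\[
q'(t)/q(t)=\langle(e+tz)^{-1},z\rangle .
\]
As $q'/q$ vanishes at infinity, it is zero. Setting $t=0$, we get $\langle e,z\rangle=0$. Now suppose that $z$ lies in an ideal consisting of nilpotent elements. Then $\langle z,u\rangle=\langle e,zu\rangle=0$ for all $u$, and so $z=0$. By (J2), $V=J_1\oplus\dots\oplus J_s$ with each $J_i$ simple.

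The ideals $J_i$ are mutually orthogonal, because $\langle u,u'\rangle=\langle e,uu'\rangle$. On $J_i$, write $\langle u,u'\rangle=\tr_i((Au)u')$ with $A\in\operatorname{End}(J_i)$, using (J3). Both forms are associative, so $A$ commutes with all multiplications. An eigenspace of $A$ is then an ideal, and hence $A$ is a scalar $k_i$. It is nonzero since $\langle\ ,\ \rangle$ is nondegenerate.

By \eqref{eq:dlog} and (J3),
\[
\frac{df}{f}=\sum_{i=1}^s k_i\,\frac{dN_i}{N_i}.
\]
The $N_i$ are irreducible and pairwise nonproportional. Taking the residue along $\{N_i=0\}$, we see that $k_i$ is the multiplicity of $N_i$ in $f$. So it is a positive integer, and $f/\prod N_i^{k_i}$ is a nonzero constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $f$ be the irreducible equation of the dual hypersurface. By biduality, $Z$ is the dual variety of $\{f=0\}$. In particular $d\ge2$, since $Z$ is not a point. By Proposition \ref{prop:Segre} and Theorem \ref{thm:B}, equality holds in \eqref{eq:Segre} if and only if $f=c\prod N_i^{k_i}$ for a semisimple Jordan algebra structure on $V$. As $f$ is irreducible, this means that $s=1$ and $k_1=1$. The table in (J4) now gives exactly the varieties in the statement.
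\end{proof}

\begin{rem}
The same argument settles the reducible case. A reduced form with nonzero Hessian determinant attains the bound of Proposition \ref{prop:Segre} if and only if it is, up to a scalar, the generic norm $N_1\cdots N_s$ of a semisimple Jordan algebra. Note also that every form in Theorem \ref{thm:B} is homaloidal: by \eqref{eq:dlog}, its gradient map is the birational map $[x]\mapsto[x^{-1}]$.
\end{rem}

We end with the application to Fano manifolds. The \emph{normalized tangent bundle} of a projective manifold $M$ of dimension $m$ is the $\mathbb{Q}$-twist $T_M\langle K_M/m\rangle$. It is called pseudoeffective if the tautological class on its projectivization is pseudoeffective.

\begin{cor}\label{cor:Fano}
Let $M$ be a Fano manifold of Picard number one and dimension at least three, equipped with a family of minimal rational curves. Suppose that the variety of minimal rational tangents at a general point is irreducible and linearly nondegenerate, and that its dual variety is a hypersurface with nonzero Hessian determinant. If the normalized tangent bundle of $M$ is pseudoeffective, then $M$ is a smooth quadric, a Grassmannian $\Gr(r,2r)$, a Lagrangian Grassmannian $\operatorname{LG}(r,2r)$, a spinor variety $\operatorname{OG}^+(2r,4r)$, or the Freudenthal variety $E_7/P_7$.
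\end{cor}

\begin{proof}
Fu and Liu \cite{FL24} proved this statement assuming the complete divisibility conjecture, which is Theorem \ref{thm:A}.
\end{proof}

\begin{thebibliography}{GKZ94}

\bibitem[Cas91]{Cas91}
M.~Casalis, \emph{Les familles exponentielles \`a variance quadratique homog\`ene sont des lois de Wishart sur un c\^one sym\'etrique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991).

\bibitem[Cha03]{Cha03}
P.-E.~Chaput, \emph{Scorza varieties and Jordan algebras}, Indag. Math. (N.S.) \textbf{14} (2003).

\bibitem[Eis80]{Eis80}
D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

\bibitem[FK94]{FK94}
J.~Faraut and A.~Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem[FL24]{FL24}
B.~Fu and J.~Liu, \emph{Normalized tangent bundle, varieties with small codegree and pseudoeffective threshold}, J. Inst. Math. Jussieu \textbf{23} (2024).

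\bibitem[GKZ94]{GKZ94}
I.~M.~Gelfand, M.~M.~Kapranov, and A.~V.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[IM14]{IM14}
A.~Iliev and L.~Manivel, \emph{On cubic hypersurfaces of dimensions 7 and 8}, Proc. Lond. Math. Soc. (3) \textbf{108} (2014).

\bibitem[Jac68]{Jac68}
N.~Jacobson, \emph{Structure and representations of Jordan algebras}, Amer. Math. Soc. Colloq. Publ., vol.~39, 1968.

\bibitem[Kim20]{Kim20}
Y.~Kim, \emph{Cubic forms having matrix factorizations by Hessian matrices}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[KS20]{KS20}
Y.~Kim and F.-O.~Schreyer, \emph{An explicit matrix factorization of cubic hypersurfaces of small dimension}, J. Pure Appl. Algebra \textbf{224} (2020).

\bibitem[Koe99]{Koe99}
M.~Koecher, \emph{The Minnesota notes on Jordan algebras and their applications}, Lecture Notes in Math., vol.~1710, Springer, 1999.

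\bibitem[PR16]{PR16}
L.~Pirio and F.~Russo, \emph{The XJC-correspondence}, J. Reine Angew. Math. \textbf{716} (2016).

\bibitem[Rus03]{Rus03}
F.~Russo, \emph{Tangents and secants of algebraic varieties: notes of a course}, Publica\c{c}\~oes Matem\'aticas do IMPA, 2003.

\bibitem[Seg51]{Seg51}
B.~Segre, \emph{Bertini forms and Hessian matrices}, J. London Math. Soc. \textbf{26} (1951).

\bibitem[Zak93]{Zak93}
F.~L.~Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monogr., vol.~127, Amer. Math. Soc., 1993.

\bibitem[Zak04]{Zak04}
F.~L.~Zak, \emph{Determinants of projective varieties and their degrees}, in: Algebraic transformation groups and algebraic varieties, Encyclopaedia Math. Sci., vol.~132, Springer, 2004.

\end{thebibliography}

\end{document}
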